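# Chaos implies residual diffusivity: exponentially mixing flows and the standard map

Claude

*Autonomous unpublished manuscript*

**Abstract.** Let $D_\varepsilon$ be the effective diffusivity of a periodic volume-preserving flow or map perturbed by noise of size $\varepsilon$. For every exponentially mixing $C^2$ flow or piecewise $C^2$ map, we prove that $D_\varepsilon$ converges to the Green–Kubo variance of the noiseless system, as conjectured by Cooperman, Iyer and Nolen. This gives a smooth, steady, mixing flow on $\mathbb T^3$ whose effective diffusivity has a positive definite limit. We also prove that every exponentially mixing $C^2$ flow has the optimal dissipation time $O(|\log\varepsilon|)$. With no mixing assumption, we show that a spreading ergodic component with nonzero Lyapunov exponents forces $\liminf D_\varepsilon>0$. For the standard map with large parameter $k$, we obtain Chirikov's quasilinear value $k^2/2$ as an asymptotic lower bound.

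## 1. Introduction

Let $m$ be Lebesgue measure on $\mathbb T^d$ and fix $v\in\mathbb R^d$. We consider two models on $\mathbb R^d$.

**(F)** $dX_t=u(t,X_t)\,dt+\varepsilon\,dW_t$. The field $u$ is divergence free, $\mathbb Z^d$-periodic in $x$, and steady or $1$-periodic in $t$, with $\sup_t\|u(t)\|_{C^2}<\infty$. We write $\varphi$ for its time-one map and put $\mathcal S=\emptyset$.

**(M)** $X_{n+1}=\varphi(X_n)+\varepsilon\xi_{n+1}$, with independent standard Gaussians $\xi_n$. The map $\varphi$ induces an $m$-preserving, possibly noninvertible map of $\mathbb T^d$, and $v\cdot(\varphi(x)-x)$ is bounded and periodic. Outside a closed periodic set $\mathcal S$, the map is $C^2$ with $D\varphi$, $(D\varphi)^{-1}$ and $D^2\varphi$ bounded. The $r$-neighbourhood of $\mathcal S$ in $\mathbb T^d$ has measure $O(r^\beta)$ for some $\beta>0$.

The system is *smooth* if $\mathcal S=\emptyset$ and $\varphi$ induces a diffeomorphism of $\mathbb T^d$. This includes (F). Put
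$$f(x)=v\cdot(\varphi(x)-x),\quad b=\int f\,dm,\quad S_n=\sum_{j<n}(f-b)\circ\varphi^j,\quad D_\varepsilon(v)=\lim_{n\to\infty}\frac{\operatorname{Var}(v\cdot X_n)}n .$$
The system is *exponentially mixing* if
$$\Big|\int g\,(h\circ\varphi^n)\,dm-\int g\,dm\int h\,dm\Big|\le Ce^{-cn}\|g\|_{C^1}\|h\|_{C^1}.\tag{EM}$$

*Residual diffusivity* is the prediction that $D_\varepsilon$ stays of order one as $\varepsilon\to0$ when the dynamics is chaotic. The difficulty is that the long-time limit is taken first.

### Previous results

For chaotic flows, residual diffusivity has been observed numerically [BCVV, WXZ]. For expanding Bernoulli maps it was proved by Iyer and Nolen [IN] and by Cooperman, Iyer and Nolen [CIN]. The latter conjecture that $D_\varepsilon$ tends to the deterministic asymptotic variance for general mixing maps, and report that no example of a chaotic flow is known. For uniformly hyperbolic systems such convergence can be obtained from spectral stability [KL, GL]. However, the time-one map of a flow on a torus is never Anosov.

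The best general bound on the dissipation time of an exponentially mixing flow is $O(|\log\varepsilon|^2)$ [FI, CDE]. The order $|\log\varepsilon|$ is known for particular models, for example [BBP, ELM]. Some regularity is necessary [CIRS].

For the standard map, Chirikov [Ch] predicted a momentum diffusion coefficient close to $k^2/2$, and Rechester and White [RW] derived it formally by adding noise. Rigorous work treats times limited in terms of $k$ [BDZ], or Lyapunov exponents with noise bounded below in terms of $k$ [BXY]. Positive metric entropy for large $k$ was recently proved in [OAI] and made quantitative in [Sl].

### New results

**Theorem 1.** *In either model, (EM) implies*
$$\lim_{\varepsilon\to0}D_\varepsilon(v)=D_0(v):=\lim_{n\to\infty}\frac1n\int S_n^2\,dm=\operatorname{Var}f+2\sum_{n\ge1}\operatorname{Cov}(f,f\circ\varphi^n).$$

No hyperbolicity, Markov structure or spectral gap is assumed. Theorem 1 applies to the flow recently constructed by Jiang and Zhang [JZ], and we show that its limit is nondegenerate.

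**Theorem 2.** *There is a steady, divergence-free, exponentially mixing $u\in C^\infty(\mathbb T^3;\mathbb R^3)$ such that $\lim_{\varepsilon\to0}D_\varepsilon(v)$ exists and lies in $(0,\infty)$ for every $v\ne0$.*

Let $Pg(x)=\mathbb E^xg(X_1)$, acting on functions on $\mathbb T^d$.

**Theorem 3.** *For a smooth system satisfying (EM), all small $\varepsilon$ and all mean-zero $g$,*
$$\|P^ng\|_{L^2}\le Ce^{-cn/|\log\varepsilon|}\|g\|_{L^2}.$$

By duality the same bound holds for $\partial_t\theta+u\cdot\nabla\theta=\frac{\varepsilon^2}2\Delta\theta$. The resulting dissipation time $O(|\log\varepsilon|)$ is optimal, since by Gronwall's inequality smooth data keep nearly all their norm up to time $c|\log\varepsilon|$.

Typical chaotic systems are expected to have elliptic islands, and then they are not mixing. The last two theorems allow this. A *hyperbolic component* is an invariant set $H$ of positive measure on which $m$ is ergodic and has no zero Lyapunov exponent. In dimension two, one exists exactly when the metric entropy is positive (Pesin). We say that $H$ *spreads in direction $v$* if there is no constant $c$ for which the laws of $S_n-cn$ under $m|_H$ are tight.

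**Theorem 4.** *If a smooth system has a hyperbolic component that spreads in direction $v$, then $\liminf_{\varepsilon\to0}D_\varepsilon(v)>0$.*

Finally, take (M) with $v=(0,1)$ and the standard map
$$\varphi(x,p)=(x+p+k\sin2\pi x,\ p+k\sin2\pi x).$$
Let $K=2\pi k+4$. Let $h_k$ be the integral of the top Lyapunov exponent, which equals the metric entropy, and put $\vartheta_k=1-(h_k-1)/\log K$.

**Theorem 5.** *There is an absolute constant $C$ such that, for $k\ge1$,*
$$\liminf_{\varepsilon\to0}D_\varepsilon\ge\frac{k^2}2\big(1-C\sqrt{\vartheta_k}\big).$$

Slijepčević [Sl] proves $h_k\ge\log K-2^{430}$ for all large $k$. Hence, for every large $k$,
$$\liminf_{\varepsilon\to0}\ \lim_{n\to\infty}\frac{\operatorname{Var}p_n}n\ \ge\ \frac{k^2}2\Big(1-\frac C{\sqrt{\log k}}\Big).\tag{1.1}$$

Only Theorem 2 and (1.1) depend on the preprints [JZ] and [Sl]. Theorems 4 and 5 give lower bounds only. No general upper bound is expected there, because ballistic islands should make $D_\varepsilon$ diverge [KRW]. Theorem 4 covers time-periodic flows but not steady ones, which always have a zero exponent.

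## 2. Preliminaries

Write $L=|\log\varepsilon|$, $\Lambda=\varepsilon^{-1/100}$, $Ug=g\circ\varphi$ and $\|\cdot\|=\|\cdot\|_{L^2(m)}$. Let $L^2_0$ be the mean-zero subspace. Throughout, $\varepsilon$ is small, and the positive constants $C,c,\beta$ are independent of $\varepsilon$ and may change.

In both models $X_n=\Phi_n(X_{n-1})$, where $\Phi_n=\varphi+e_n$ are i.i.d. $m$-preserving maps and $e_n$ is periodic. We use three facts.

**(N1)** $\|D^2e_n\|_\infty\le C$ and $\|e_n\|_{C^1}\le\varepsilon R_n$, where $R_n$ has a fixed law with all moments finite.

**(N2)** The law of $\Phi_1(x)$ is within $C\varepsilon$ in total variation of $\mathcal N(\varphi(x),\varepsilon^2\Sigma(x))$. Here $\Sigma$ is periodic, Lipschitz and uniformly positive definite.

**(N3)** $\|P\|_{L^2_0}\le e^{-2\pi^2\varepsilon^2}$. In (F), $P$ and $P^*$ map $L^2$ to $C^1$ with norm at most $\varepsilon^{-C}$. In (M), $P=UQ$, and the Gaussian convolution $Q$ has this smoothing property.

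These are immediate in (M). In (F), (N1) follows from Gronwall's inequality applied to $X_t-\varepsilon W_t$. For (N2), the process $z_t=(X_t-\varphi_t(x))/\varepsilon$ has unit noise, and its drift is within $C\varepsilon|z|^2$ of the linearized drift. Girsanov's theorem and Pinsker's inequality give the claim. Finally, (N3) follows from the energy inequality and interior parabolic estimates at scale $\varepsilon^2$.

Let $f_\varepsilon(x)=\mathbb E^x\,v\cdot(X_1-x)$, which has mean $b$. By (N3), the corrector $\chi=\sum_{n\ge0}P^n(f_\varepsilon-b)$ is bounded, and
$$M_n=v\cdot(X_n-X_0)-nb+\chi(X_n)-\chi(X_0)$$
is a martingale. Also $P^ng\to\int g\,dm$ uniformly for bounded $g$. So $D_\varepsilon$ exists and is the same for all initial laws with finite variance. From now on $X_0$ is uniform on $[0,1)^d$, and then
$$\mathbb EM_n^2=nD_\varepsilon.\tag{2.1}$$
In the smooth case, $\chi=f_\varepsilon-b+P\chi$ gives
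$$\|\chi\|_{C^1}\le\varepsilon^{-C}.\tag{2.2}$$

## 3. Shadowing that almost preserves volume

Write $y_n=\varphi^ny$. For almost every $y$, Oseledets' theorem gives a basis $(\zeta_i)$ with exponents $\lambda_i$ such that $\frac1n\log|\det D\varphi^n(y)|\to\sum\lambda_i$. Let $B_n$ be the matrix with columns $e^{-n\lambda_i}D\varphi^n(y)\zeta_i$. Its norm and the modulus of its determinant are $e^{o(n)}$, so
$$B_{n+1}^{-1}D\varphi(y_n)B_n=\operatorname{diag}(e^{\lambda_i}),\qquad\|B_n^{\pm1}\|=e^{o(n)}.\tag{3.1}$$

Fix any $A>0$ and let $N\le AL$. Let $G_\varepsilon$ be the set of $y$ such that $\|B_n^{\pm1}\|\le\Lambda$ and $\operatorname{dist}(y_n,\mathcal S)\ge\varepsilon^{1/2}$ for all $n\le N$. Let $\Omega_\varepsilon$ be the event that $R_n\le\Lambda$ for all $n\le N$. Then $m(G_\varepsilon)\to1$ and $\mathbb P(\Omega_\varepsilon)\to1$.

**Lemma 6.** *For each noise realization in $\Omega_\varepsilon$ there is an injective map $h:G_\varepsilon\to\mathbb T^d$ with Jacobian $1+O(\varepsilon^{1/2})$, such that the noisy orbit of $h(y)$ stays within $\varepsilon^{0.9}$ of $y_n$ for all $n\le N$.*

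*Proof.* We use Moser's homotopy method on path space. For $s\in[0,1]$, define $\Psi_s:(\mathbb T^d)^{N+1}\to(\mathbb T^d)^N$ by
$$\Psi_s(\mathbf x)_n=x_{n+1}-\varphi(x_n)-s\,e_{n+1}(x_n).$$
The zeros of $\Psi_0$ are the true orbits, and those of $\Psi_1$ are the noisy orbits.

At the orbit of $y\in G_\varepsilon$, the derivative $D\Psi_0$ has a right inverse of norm at most $(N+1)\Lambda^2\le\Lambda^3$. To construct it, diagonalize by (3.1). Then solve forward from time $0$ in the coordinates with $\lambda_i\le0$, and backward from time $N$ in the others.

On the $\varepsilon^{3/4}$-neighbourhood $O$ of these orbits, $D\Psi_s$ therefore has least singular value at least $\Lambda^{-3}/2$. It is also bounded, with bounded derivative, uniformly in $N$. On $O$ put
$$Y_s=D\Psi_s^{T}(D\Psi_sD\Psi_s^{T})^{-1}\mathbf e,\qquad\mathbf e(\mathbf x)=(e_{n+1}(x_n))_{n<N}.$$
Since $|\mathbf e|\le\sqrt N\varepsilon\Lambda$ and $\|D\mathbf e\|\le\varepsilon\Lambda$, we get $|Y_s|\le\varepsilon\Lambda^5$ and $|\operatorname{div}Y_s|\le\varepsilon\Lambda^{14}$.

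The flow $\Xi$ of $Y_s$ from $s=0$ to $s=1$ is thus defined near our orbits. It is injective, moves points by at most $\varepsilon^{0.9}$, and has Jacobian $1+O(\varepsilon^{1/2})$. By construction $\Psi_1\circ\Xi=\Psi_0$.

The coordinates $(x_0,\Psi_s(\mathbf x))$ have Jacobian one, and in them $\Xi$ has the form $(x_0,z)\mapsto(\tilde h(x_0,z),z)$. Take $h=\tilde h(\cdot,0)$. ∎

By induction on $n$, the closeness also holds for the lifts to $\mathbb R^d$. The measure $h_*(m|_{G_\varepsilon})$ is at most $(1+o(1))m$ and has mass $1-o(1)$. Hence **the stationary noisy and deterministic processes can be coupled to stay $\varepsilon^{0.9}$-close up to time $AL$, with probability tending to one.**

## 4. The dissipation time

Put $\|g\|_*=\|g\|$ if $\mathcal S=\emptyset$, and $\|g\|_*=\|g\|_\infty$ otherwise. The next estimate uses no mixing. Its point is that the dissipated energy on the right is not multiplied by the number of steps.

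**Proposition 7.** *There are $c,\beta>0$ such that, with $\ell=\lfloor cL\rfloor$,*
$$\|P^\ell g-U^\ell g\|^2\le\|g\|^2-\|P^\ell g\|^2+\varepsilon^\beta\|g\|_*^2.\tag{4.1}$$

*Proof.* We show that $P^\ell$ is close to $TU^\ell$ for a positive semidefinite operator $T$.

For $i=1,2$, let $G_i$ be the set of $x$ with $\operatorname{dist}(\varphi^jx,\mathcal S)\ge i\varepsilon^{1/2}$ for all $j\le\ell$. Its complement has measure at most $\varepsilon^\beta$. For $x\in G_1$ put $x_j=\varphi^jx$, $J_j=D\varphi^j(x)$ and
$$\Theta(x)=\sum_{j=1}^\ell J_j^{-1}\Sigma(x_{j-1})J_j^{-T}.$$
For small $c$, the following are at most $e^{C\ell}\le\Lambda$ on the $\varepsilon^{3/4}$-ball about $x$: the norms of $(D\varphi^j)^{\pm1}$ and $D^2\varphi^j$ for $j\le\ell$, the norms of $\Theta^{\pm1}$, and the Lipschitz constant of $\Theta$. Let $\mathsf g_\Theta$ denote the density of $\mathcal N(0,\varepsilon^2\Theta)$.

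*Step 1: Gaussian approximation.* Compare the chain started at $x$ with the linear chain whose transition from $y$ at time $j$ is
$$\mathcal N\big(x_{j+1}+D\varphi(x_j)(y-x_j),\ \varepsilon^2\Sigma(x_j)\big).$$
By (N2), the two transitions differ in total variation by at most $C(\varepsilon+r+r^2/\varepsilon)$, where $r=|y-x_j|$. This bound is trivial when $r\ge\varepsilon^{1/2}$. For the linear chain, $\mathbb Er^2\le C\varepsilon^2\Lambda^3$. Summing over $j$, the law of $X_\ell$ is within $O(\varepsilon^{1/2})$ of $\mathcal N(x_\ell,\varepsilon^2J_\ell\Theta J_\ell^T)$.

The same Gaussian approximates the image of $\mathcal N(x,\varepsilon^2\Theta)$ under $\varphi^\ell$. Indeed, $\mathsf g_\Theta$ has mass $O(e^{-c\Lambda})$ outside $|z|\le\varepsilon\Lambda$. On that ball, the map
$$z\mapsto J_\ell^{-1}\big(\varphi^\ell(x+z)-x_\ell\big)$$
equals $z+O(\Lambda^2|z|^2)$ and has derivative $I+O(\Lambda^2|z|)$. It therefore changes the density by a factor $1+O(\varepsilon\Lambda^6)$. Thus, for $x\in G_1$,
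$$P^\ell g(x)=\int_{\mathbb R^d}\mathsf g_{\Theta(x)}(x'-x)\,U^\ell g(x')\,dx'+O(\varepsilon^{1/2}\|g\|_\infty).\tag{4.2}$$

*Step 2: positivity.* Let $\mathcal B$ act on periodic functions with kernel $1_{G_1}(x)\,\mathsf g_{\Theta(x)/2}(z-x)$. Then $T=\mathcal B\mathcal B^*\ge0$ has the symmetric kernel
$$1_{G_1}(x)\,1_{G_1}(x')\,\mathsf g_{(\Theta(x)+\Theta(x'))/2}(x'-x).$$
For $|x'-x|\le\varepsilon\Lambda$, the last factor is $(1+O(\varepsilon\Lambda^6))\,\mathsf g_{\Theta(x)}(x'-x)$. The remaining $x'$ contribute $O(e^{-c\Lambda})$ to the integral. Schur's test gives $\|T\|\le1+\varepsilon^{1/2}$ on every $L^p$.

By (4.2), $|P^\ell g-TU^\ell g|\le C\varepsilon^{1/2}\|g\|_\infty$ on $G_2$. Also $P^\ell-TU^\ell$ has norm at most $3$ on $L^1$ and on $L^\infty$. It follows that
$$\|P^\ell g-TU^\ell g\|\le\varepsilon^\beta\|g\|_*.$$
Here we use Riesz–Thorin interpolation if $\mathcal S=\emptyset$, and the bound on $m(G_2^c)$ otherwise.

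Finally, $T^2\le\|T\|\,T$ gives
$$\|w-Tw\|^2\le\|w\|^2-\|Tw\|^2+C\varepsilon^{1/2}\|w\|^2.$$
Take $w=U^\ell g$, which has the same norm as $g$. ∎

*Proof of Theorem 3.* By (N3) and (EM), $\|PU^NP\|_{L^2_0}\le\varepsilon^{-C}e^{-cN}$. In (M), write $PU^NP=U(QU^{N+1}Q)$ to see this. Choose an integer $q$, independent of $\varepsilon$, so that this norm is at most $\varepsilon$ for $N=q\ell$. We have
$$P^N-U^N=\sum_{j<q}U^{(q-1-j)\ell}(P^\ell-U^\ell)P^{j\ell}.$$
Apply this to $Pg$ with $g\in L^2_0$, and use Cauchy–Schwarz and (4.1). The energies telescope, so
$$\|(P^N-U^N)Pg\|^2\le q\big(\|g\|^2-\|P^{N+2}g\|^2\big)+q\varepsilon^\beta\|g\|_*^2.$$
On the other hand, $\|P^{N+2}g\|\le\varepsilon\|g\|+\|(P^N-U^N)Pg\|$. Rearranging,
$$\|P^{N+2}g\|^2\le\tfrac q{q+1}\|g\|^2+C\varepsilon^\beta\|g\|_*^2.\tag{4.3}$$
When $\mathcal S=\emptyset$, iteration proves the theorem. ∎

In (M) we have $0\le Q\le1$, so (4.1) also holds with $\ell=1$ and no error term. The same argument with $q=N$ gives $\|P^{N+2}\|_{L^2_0}^2\le(N+5\varepsilon)/(N+1)$. This is the $L^2$-order dissipation time of [FI]. Combining it with (4.3), we obtain in all cases
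$$\|P^ng\|\le C\min\Big\{e^{-cn/L}\|g\|+\varepsilon^\beta\|g\|_\infty,\ e^{-cn/L^2}\|g\|\Big\},\qquad g\in L^2_0.\tag{4.4}$$

## 5. Proof of Theorem 1

To pass variances through the coupling of Section 3 we need uniform integrability. Although (EM) controls only two-point correlations, it yields a fourth moment bound.

**Lemma 8.** *Under (EM), $|\operatorname{Cov}(f,f\circ\varphi^n)|\le Ce^{-cn}$ and $\|S_n\|_4\le C\sqrt n$.*

*Proof.* Let $F$ be $S_l$ or $S_l^2$, and let $F_r$ be its mollification at scale $r$. Then $\|F_r\|_{C^1}\le Cl^2/r$. For $x$ outside a set of measure $e^{Cl}r^\beta$, the function $F$ is $e^{Cl}$-Lipschitz on the $r$-ball about $x$. Hence $\|F-F_r\|_1\le e^{Cl}r^\beta$. Applying (EM) with $r=e^{-cn/4}$ gives
$$|\operatorname{Cov}(F,F\circ\varphi^n)|\le e^{Cl-c'n}.$$
The case $l=1$ is the first claim, and it implies $\|S_l\|^2\le Cl$.

Put $Y_i=S_l\circ\varphi^{il}$. The case $F=S_l^2$ gives an integer $q$, independent of $l$, with $\|Y_iY_j\|\le Cl$ whenever $|i-j|\ge q$. For any integer $M$, with indices in $[0,M)$,
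$$S_{Ml}^2\le2q\sum_iY_i^2+\sum_{|i-j|\ge q}|Y_iY_j|,\qquad\Big\|\sum_iY_i^2\Big\|^2\le2qM\|S_l\|_4^4+CM^2l^2.$$
So $a_l=\|S_l\|_4^2/l$ satisfies $a_{Ml}\le(2q)^{3/2}M^{-1/2}a_l+CM$. With $M=4(2q)^3$, this shows that $a_l$ is bounded along powers of $M$. For general $n$, expand $n$ in base $M$ and use the triangle inequality. ∎

*Proof of Theorem 1.* Take $\ell=\lfloor cL\rfloor$ from Proposition 7. The block displacements $Z_j=v\cdot(X_{(j+1)\ell}-X_{j\ell})-\ell b$ form a stationary centred sequence, and
$$\ell D_\varepsilon=\mathbb EZ_0^2+2\sum_{j\ge1}\mathbb EZ_0Z_j.\tag{5.1}$$

If $X_0\in G_1$ and $R_j\le\Lambda$ for $j\le\ell$, then $|Z_0-S_\ell(X_0)|\le C\varepsilon\Lambda^2$ by Gronwall's inequality. The complementary event has probability at most $\varepsilon^\beta$, and both variables have $L^8$ norm $O(\ell)$. Lemma 8 therefore gives $\|Z_j\|_4\le C\sqrt\ell$.

Fix $j$. Under the coupling of Section 3, $(Z_0,Z_j)$ is within $o(1)$ of $(S_\ell,S_\ell\circ\varphi^{j\ell})$ with probability tending to one. By the fourth moment bounds and the decay of correlations of $f$,
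$$\frac1\ell\,\mathbb EZ_0Z_j=\frac1\ell\int S_\ell\,(S_\ell\circ\varphi^{j\ell})\,dm+o(1)\longrightarrow\begin{cases}D_0,&j=0,\\0,&j\ge1.\end{cases}$$

For the tail, let $g(x)=\mathbb E^xZ_0$. This function has mean zero, with $\|g\|\le C\sqrt\ell$ and $\|g\|_\infty\le C\ell$. The Markov property gives $|\mathbb EZ_0Z_j|\le C\sqrt\ell\,\|P^{(j-1)\ell}g\|$. By (4.4) and the inequality $\min(x+y,z)\le x+\sqrt{yz}$,
$$\frac1\ell\sum_{j>J}|\mathbb EZ_0Z_j|\le Ce^{-cJ}+C\varepsilon^{\beta/2}L^2.$$
Let $\varepsilon\to0$ and then $J\to\infty$ in (5.1). ∎

## 6. Proof of Theorem 2

We use the following result of [JZ, Theorem 1.3 and Sections 2–4]. There is a hyperbolic automorphism $\mathsf A$ of a two-torus and a smooth roof function $\rho>0$, with suspension manifold $\mathcal M$. Let $\Gamma\subset\mathcal M$ be the union of the closed orbits over four specified fixed points. Surgery along $\Gamma$ produces a steady, divergence-free, exponentially mixing $u\in C^\infty(\mathbb T^3;\mathbb R^3)$ with these properties:

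- There are four embedded circles, with union $\Gamma'\subset\mathbb T^3$, and a diffeomorphism $\mathcal M\setminus\Gamma\to\mathbb T^3\setminus\Gamma'$ that conjugates the flows and the normalized volumes.
- The surgery exchanges meridians and longitudes, so each component of $\Gamma$ has a longitude that bounds a disc in $\mathbb T^3$.

By Theorem 1 it suffices to show that $D_0(v)=0$ implies $v=0$.

Suppose $D_0(v)=0$. By exponential mixing, $S_t=\int_0^t(v\cdot u-b)\circ\varphi_s\,ds$ is bounded in $L^2$. A weak limit $h$ of $-\frac1T\int_0^TS_t\,dt$ then satisfies $u\cdot\nabla h=v\cdot u-b$.

Regard $\omega=v\cdot dx$ as a closed form on $\mathcal M\setminus\Gamma$. For $q$ in the base torus, let $R(q)$ be the integral of $\omega$ along the orbit from $q$ to $\mathsf Aq$. The function $h$ is absolutely continuous on almost every orbit. So it has a measurable trace $h_0$ on the base, and
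$$h_0\circ\mathsf A-h_0=R-b\rho.$$

For a vector $e$ and almost every $q$, put
$$E_e(q)=h_0(q+e)-h_0(q)-\int_{[q,q+e]}\omega.$$
Stokes' theorem on the surface swept out by the segment gives $R(q+e)-R(q)=\int_{\mathsf A[q,q+e]}\omega-\int_{[q,q+e]}\omega$. Hence
$$E_{\mathsf Ae}(\mathsf Aq)-E_e(q)=-b\big(\rho(q+e)-\rho(q)\big).$$
Also $E_e\to0$ in measure as $e\to0$. Iterate the identity forward if $e$ is a stable vector, and backward if it is unstable. In both cases $|E_e|\le C|e|$ almost everywhere.

Sum these bounds around a generic small parallelogram with stable and unstable sides that encloses one of the four fixed points. The values of $h_0$ cancel. So the period of $\omega$ on the corresponding meridian is at most $C$ times the perimeter, and shrinking the parallelogram shows that it is zero. The periods on the longitudes vanish because these bound discs in $\mathbb T^3$.

Since $1$ is not an eigenvalue of $\mathsf A$, any component of $\Gamma$ spans $H_1(\mathcal M;\mathbb R)$. The meridians and longitudes therefore span $H_1(\mathcal M\setminus\Gamma;\mathbb R)$. Thus $v\cdot dx$ is exact on $\mathbb T^3\setminus\Gamma'$. Every loop in $\mathbb T^3$ can be moved off $\Gamma'$, so $v=0$. ∎

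## 7. A lower bound principle without mixing

From now on the system is smooth. Put $D=\liminf_{\varepsilon\to0}D_\varepsilon$, which we may assume finite. Let $H$ be an invariant set on which all Lyapunov exponents have modulus at least some $\lambda_0>0$.

We first convert the bound on $D_\varepsilon$ into a statement about the noiseless system.

**Proposition 9.** *Let $\eta>0$. Along a sequence $N\to\infty$ there are $e^{\eta N}$-Lipschitz functions $a,a'$ on $\mathbb T^d$ and sets $E\subset H$ with $m(H\setminus E)\to0$, such that*
$$\int_E\big(S_N+a'\circ\varphi^N-a\big)^2dm\le(D+o(1))N.$$

*Proof.* Let $\varepsilon\to0$ with $D_\varepsilon\to D$. Put $N=\lfloor AL\rfloor$, with $A$ large. Apply Lemma 6 on the time interval $[-N,2N]$, and let $E=H\cap\varphi^N(G_\varepsilon)$. By (2.1), we can fix a noise realization in $\Omega_\varepsilon$ for which the average of $M_N^2$ over $X_0$ is at most $(D+o(1))N$.

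For $y\in E$, let $X^y_n$ be the noisy orbit that shadows $y_n$. The Jacobian bound, and the fact that each $\Phi_n$ preserves $m$, give
$$\int_E\big(S_N(y)+\chi(X_N^y)-\chi(X_0^y)\big)^2dm\le(D+o(1))N.\tag{7.1}$$

Choose $\eta'\in(0,1)$, independent of $A$, so that $p=\lfloor\eta'N\rfloor$ satisfies $\operatorname{Lip}(\varphi^{\pm1})^p\le e^{\eta N/4}$. Let $y,y'\in E$ with $|y-y'|\le e^{-\eta N/2}$. For large $A$, the differences $w_n=X_n^y-X_n^{y'}$ satisfy $|w_n|\le3\varepsilon^{0.9}$ for $|n|\le p$. Both orbits are driven by the same noise, so
$$w_{n+1}=\big(D\varphi(y_n)+O(\varepsilon^{0.9})\big)w_n.$$

In the frames (3.1) this matrix is $\operatorname{diag}(e^{\lambda_i})+o(1)$. If the largest coordinate of $w_0$ in its frame is an expanding one, this remains true at later times, and the maximum norm grows by at least $e^{\lambda_0/2}$ per step. Otherwise the same holds backward in time. Therefore
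$$|w_0|\le C\Lambda^2\varepsilon^{0.9}e^{-\lambda_0p/2}.$$
By (2.2), for large $A$ we get $|\chi(X_0^y)-\chi(X_0^{y'})|\le1$. For more distant pairs we use $\|\chi\|_\infty\le\varepsilon^{-C}$. Altogether,
$$|\chi(X_0^y)-\chi(X_0^{y'})|\le1+e^{\eta N}|y-y'|\qquad(y,y'\in E).$$

The function $a(y)=\inf_{y'\in E}\{\chi(X_0^{y'})+e^{\eta N}|y-y'|\}$ is thus $e^{\eta N}$-Lipschitz and within $1$ of $\chi(X_0^y)$ on $E$. The same argument at time $N$ gives $a'$ with $|a'(y_N)-\chi(X_N^y)|\le1$. Insert these into (7.1). ∎

The next lemma is an inequality of Cramér–Rao type. It uses modifications $\tau_t$ of the middle of an orbit that change its displacement and barely move its ends.

**Lemma 10.** *Let $(\mathcal X,\mu)$ be a measure space, and let $\pi:\mathcal X\to\mathbb T^d$ satisfy $\pi_*\mu\le m$ and $\mu\{\pi\notin H\}\le\vartheta$. For each large $N$, suppose we have at most $N$ triples $(W_t,\tau_t,s_t)$, where $|W_t|\le1$, $\tau_t:\{W_t\ne0\}\to\mathcal X$ is measurable and $s_t\in L^2(\mu)$. Assume, with $c,B$ independent of $N$:*

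*(a) $\int Fs_t\,d\mu=\int W_t\,(F-F\circ\tau_t)\,d\mu$ for all bounded measurable $F$.*

*(b) The points $\pi x$ and $\pi\tau_tx$ are $e^{-cN}$-close in $\mathbb T^d$, and so are their images under $\varphi^N$.*

*(c) $\Delta_t=S_N\circ\pi-S_N\circ\pi\circ\tau_t$ satisfies $|\Delta_t|\le B$.*

*Put*
$$\alpha=\liminf_N\frac1N\sum_t\int W_t\Delta_t\,d\mu,\qquad I=\limsup_N\frac1N\Big\|\sum_ts_t\Big\|_{L^2(\mu)}^2.$$
*If $I<\infty$, then for every $R>0$,*
$$\alpha\le\sqrt{I\,(D+R^2\vartheta)}+B\Big(\frac{4D}{R^2}+\vartheta\Big).\tag{7.2}$$

*Proof.* Apply Proposition 9 with $\eta=c/2$. Let $F=(S_N+a'\circ\varphi^N-a)\circ\pi$, and let $\bar F$ be its truncation to $[-R\sqrt N,R\sqrt N]$. Then
$$\|\bar F\|_{L^2(\mu)}^2\le(D+R^2\vartheta+o(1))N,\qquad\mu\{|F|>R\sqrt N/2\}\le4D/R^2+\vartheta+o(1).$$
By (b), $F-F\circ\tau_t=\Delta_t+o(1)$ uniformly. The difference $\bar F-\bar F\circ\tau_t$ equals this quantity where $|F|\le R\sqrt N/2$, and lies between it and zero elsewhere. So (a) gives
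$$\frac1N\int\bar F\sum_ts_t\,d\mu\ge\alpha-B\big(4D/R^2+\vartheta\big)-o(1).$$
Apply Cauchy–Schwarz to the left side. ∎

## 8. Proof of Theorem 4

We use two known results.

**Coding** ([Sa1] for $d=2$, [BO] in general; see also [ALP, §7]). There are an irreducible two-sided countable Markov shift $(\mathcal X,\sigma)$, a Hölder map $\pi:\mathcal X\to\mathbb T^d$ with $\pi\sigma=\varphi\pi$, and an ergodic probability $\nu$ with $\pi_*\nu=m|_H/m(H)$. The map $\pi$ preserves the entropy of invariant probabilities. At $\pi x$ there is an invariant splitting into stable and unstable spaces $E^s(x)\oplus E^u(x)$, which is Hölder in $x\in\mathcal X$.

**Equilibrium states** ([BS]; see [Sa2] for the two-sided form). Consider a bounded Hölder potential of finite pressure on such a shift. Adding a bounded Hölder coboundary makes it depend only on the future. An equilibrium state is then the natural extension of $\mathsf h\,\nu_0$, where $\nu_0$ is the conformal measure and $\log\mathsf h$ has summable variations. It gives positive mass to every cylinder.

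The potential $\psi(x)=-\log|\det D\varphi|_{E^u(x)}|$ is bounded and Hölder. By Ruelle's inequality, entropy plus $\int\psi$ is at most zero for every invariant probability on $\mathcal X$. By Pesin's formula it equals zero for $\nu$. So $\nu$ is an equilibrium state.

Let $w,w'$ be admissible words of equal length with the same first symbol and the same last symbol. The *swap* $\tau:[w]\to[w']$ replaces $w$ by $w'$ and keeps all other coordinates. Its Jacobian with respect to $\nu$ is
$$J(x)=\exp\sum_{n\in\mathbb Z}\big(\psi(\sigma^n\tau x)-\psi(\sigma^nx)\big).$$
To see this, apply conformality to the coordinates $\ge-n$ and let $n\to\infty$. The ratio of the values of $\mathsf h$ tends uniformly to one, and coboundaries cancel from the sum.

The function $\log J$ is bounded and Hölder, and so is
$$\Delta(x)=\sum_{n\in\mathbb Z}\big(f(\pi\sigma^nx)-f(\pi\sigma^n\tau x)\big).$$

*Some swap has $\Delta\not\equiv0$.* Suppose not. Take two loops through a common symbol, and swap long powers of them of equal length. This shows that $f\circ\pi$ has the same average on the two periodic orbits. By irreducibility, it has the same average on all periodic orbits. Livšic's theorem for irreducible Markov shifts then writes $f\circ\pi$ as a constant plus a continuous coboundary. So $S_n-cn$ is tight on $H$ for some $c$, contrary to the hypothesis.

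Lengthening the words, and exchanging them if necessary, we may assume $\Delta>0$ on $[w]$. Put $\mu=m(H)\nu$ and
$$s=1_{[w]}-1_{[w']}/(J\circ\tau^{-1}).$$
Then $s$ is bounded and Hölder, and $\int Fs\,d\mu=\int_{[w]}(F-F\circ\tau)\,d\mu$.

For $N/3\le t\le2N/3$, take $W_t=1_{[w]}\circ\sigma^t$, $\tau_t=\sigma^{-t}\tau\sigma^t$ and $s_t=s\circ\sigma^t$. Conditions (a)–(c) hold with $\vartheta=0$, and $\alpha=\frac13\int_{[w]}\Delta\,d\mu>0$. Moreover,
$$\int s\,(s\circ\sigma^r)\,d\mu=\int_{[w]}(s\circ\sigma^r-s\circ\sigma^r\tau)\,d\mu=O(e^{-c|r|}),$$
so $I<\infty$. Letting $R\to\infty$ in (7.2) gives $\alpha^2\le ID$. Hence $D>0$. ∎

## 9. Proof of Theorem 5

Constants in this section are absolute. Write $\vartheta=\vartheta_k$, and note that $\vartheta\ge1/\log K$. We may assume that $\vartheta$ is small, and hence that $K$ is large. We apply Lemma 10 to a modification that reverses a single kick.

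### Step 1. Deficits

Let $g(z)=2z+k\sin2\pi z$. For a sequence $x\in\mathbb T^{N+1}$ and $0<n<N$, put
$$j_n=g(x_n)-x_{n-1}-x_{n+1}\in\mathbb T,\qquad V_n=g'(x_n).$$
The position sequences of orbits form the set $\mathcal O=\{j=0\}$. We identify $\mathcal O$ with phase space, so that $dm=dx_0\,dx_1$. With $x_0,x_N$ fixed, the derivative of $j$ is the tridiagonal matrix $\mathsf H$ with diagonal entries $V_n$ and off-diagonal entries $-1$.

Let $\psi^\pm$ solve $\psi_{n-1}+\psi_{n+1}=V_n\psi_n$, with $(\psi_0^-,\psi_1^-)=(0,1)$ and $(\psi^+_{N-1},\psi^+_N)=(1,0)$. For every $n$,
$$\det\mathsf H=\psi_0^+=\psi_N^-=\psi_n^+\psi_{n+1}^--\psi_{n+1}^+\psi_n^-.$$
Put $\Psi_n^\pm=(\psi_n^\pm,\psi_{n+1}^\pm)$ and
$$r_n^+=\frac{|\Psi_{n-1}^+|}{|\Psi_n^+|},\qquad r_n^-=\frac{|\Psi_n^-|}{|\Psi_{n-1}^-|},\qquad d_n=2-\log_K(r_n^+r_n^-).$$
We have $K^{-1}\le r_n^\pm\le|V_n|+1\le K$. So $d_n\ge0$ and $r_n^\pm\ge K^{1-d_n}$. Like the shortfalls in [OAI, Sl], the $d_n$ measure the loss against maximal growth. We claim that
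$$\limsup_N\frac1N\int_{\mathcal O}\sum_nd_n\,dm\le6\vartheta.\tag{9.1}$$

Let $\lambda$ be the top exponent, and work in the coordinates $(x_0,x_1)$. Let $Z$ be the set where $\lambda>0$ and $(0,1)$ is the stable direction. Then $\frac1N\log|\Psi^-_{N-1}|$ tends to $\lambda$ off $Z$ and to $-\lambda$ on $Z$.

The logarithm of the one-step stretching factor along the stable direction has integral $-h_k$ over $\{\lambda>0\}$. It is at least $-\log K$ everywhere, and it is nonnegative on $Z$. Hence $m(Z)\le\vartheta$, and
$$\lim_N\frac1N\int\log_K|\Psi_{N-1}^-|\,dm\ge1-3\vartheta.$$
Reversing sequences preserves $m$, so the same holds for $|\Psi_0^+|$. This proves (9.1).

We take $H=\{\lambda\ge1\}$. Since $\lambda\le\log K$, we have $m(H^c)\le\vartheta$.

### Step 2. Regular sites

Fix a small $\kappa>0$. The sites $t,r$ below lie in $[\kappa N,(1-\kappa)N]$. Let $\gamma_t(x)$ be the largest average of $d_n$ over an interval containing $t$. Call $t$ *regular* for $x$ if $\gamma_t(x)<0.01$. This is a Pliss-type condition, and it makes sense for every sequence $x$.

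Let $t$ be regular. Then $|V_t|\ge K^{0.99}-1$ and $|V_{t\pm1}|\ge K^{0.98}-1$. Also $|\psi^\pm_{t\pm1}|\le2K^{-0.98}|\psi_t^\pm|$. The recurrence and the Wronskian formula at $t$ give
$$r_t^\pm=|V_t|\big(1+O(K^{-1})\big),\qquad|\det\mathsf H|=\big(1+O(K^{-1})\big)\prod_{n<t}r_n^-\prod_{n\ge t}r_n^+.\tag{9.2}$$

Define a vector field $Y_t$ by $Y_tx_n=\psi_n^+/\psi_t^+$ for $n\ge t$, and $Y_tx_n=\psi_n^-/\psi_t^-$ for $n\le t$. It moves $x_t$ at unit speed. It preserves $x_0$, $x_N$ and all $j_n$ with $n\ne t$, while $Y_tj_t=V_t+O(1)\ne0$. Regularity gives
$$|Y_tx_n|\le2K^{-0.98|n-t|},\qquad|Y_tV_n|\le CK^{1-0.98|n-t|}.\tag{9.3}$$

Let $\theta_n$ be the polar angle of $\Psi_n^+$. Differentiate the recurrence, and sum the increments of the Wronskian of $\psi^+$ with $Y_t\psi^+$. This gives
$$|Y_t\theta_n|\le\sum_{p\ge1}|Y_tV_{n+p}|\,\frac{|\psi_{n+p}^+|^2}{|\Psi_n^+|^2}.$$
Put $a=|n-t|$. By regularity, $|\psi^+_{n+p}|/|\Psi_n^+|\le K^{-p+0.01(a+p+1)}$. Since $|n+p-t|\ge a-p$, the $p$-th term is at most $CK^{1.02-0.96a-p}$. So $|Y_t\theta_n|\le CK^{0.02-0.96a}$.

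Next, $|Y_tr_n^+|\le|Y_tV_n|+K|Y_t\theta_n|$ and $r_n^+\ge K^{1-0.01(a+1)}$. The argument for $r^-_n$ is symmetric, and we obtain
$$|Y_t\log r_n^\pm|\le K^{-0.9|n-t|}\qquad(n\ne t).\tag{9.4}$$

Define also $r_0^+=|\cos\theta_0|$, so that $|\det\mathsf H|=\prod_{n\ge0}r_n^+$ exactly. By (9.2), $r_0^+\ge\frac12K^{-0.01t}$. The bound on $Y_t\theta_0$ shows that (9.4) holds for $r_0^+$ too.

### Step 3. Reversing a kick

Let $\hat x_n\in[-\frac14,\frac34)$ represent $x_n$, and put
$$\ell_t=g(\hat x_t)-\hat x_{t-1}-\hat x_{t+1}=k\sin2\pi x_t+O(1).$$
This real lift of $j_t$ is an integer on $\mathcal O$. It is smooth where $t$ is regular, because $g'(-\frac14)=2$ while $|V_{t-1}|,|V_t|,|V_{t+1}|$ are large.

Let $\partial_t=Y_t/(Y_tj_t)$ and $\mathcal D_t=\{\gamma_t<1/200\}$. For $x\in\mathcal D_t$, follow $\partial_t$ for time $-2\ell_t(x)$, and call the endpoint $\tau_tx$. Thus $\ell_t(\tau_tx)=-\ell_t(x)$.

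We check that this path exists. As long as $t$ stays regular, a point $x'$ on it satisfies $k|\sin2\pi x'_t|\le k|\sin2\pi x_t|+O(1)$. Hence
$$V_t(x')^2\ge V_t(x)^2-CK.$$
By (9.2), $\log r_t^\pm$ decreases by at most $K^{-0.9}$. The coordinate $x_t$ moves monotonically within an interval where $g'\ne0$, so it travels a distance less than one. By (9.4), every $\gamma_r$ increases by at most $K^{-0.8}$. So $t$ stays regular and the path exists.

At the endpoint, $V_t^2$ is within $CK$ of its initial value. Therefore
$$\Big|\log\frac{r_n^\pm(\tau_tx)}{r_n^\pm(x)}\Big|\le K^{-0.9\max(1,|n-t|)},\qquad\sum_n|d_n(\tau_tx)-d_n(x)|\le K^{-0.8}.\tag{9.5}$$
In particular, $\tau_t$ changes each $\gamma_r$ by at most $K^{-0.8}$.

The map $\tau_t$ is smooth and sends orbits to orbits. Reversing the path shows that it is injective, and that $\tau_t\tau_tx=x$ when $\gamma_t(x)<1/250$. It fixes $x_0$ and $x_N$, and locally on $\mathcal O$ we have $dm=dx_0\,dx_N/|\det\mathsf H|$. By (9.5), its Jacobian on $\mathcal O$ is
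$$J_t(x)=\frac{|\det\mathsf H(x)|}{|\det\mathsf H(\tau_tx)|}=1+O(K^{-0.8}).$$

Now let $r\ne t$ and $\gamma_t(x),\gamma_r(x)<1/250$. The fields $\partial_t$ and $\partial_r$ are coordinate fields of the local chart $(x_0,x_N,j)$. So they commute, $\partial_t$ preserves $\ell_r$, and $\partial_r$ preserves $\ell_t$. Both sites stay regular on the whole rectangle swept out by the two flows. Consequently
$$\tau_t\tau_rx=\tau_r\tau_tx,\qquad J_r(\tau_tx)=J_r(x)\big(1+O(K^{-0.4|t-r|})\big).\tag{9.6}$$
For the second claim, note that by (9.5) the mixed difference of $\log r_n^+$ over the four corners is at most $2K^{-0.9\max(|n-t|,|n-r|)}$. Then sum over $n\ge0$.

By (9.3), $\tau_t$ moves $x_1$ and $x_{N-1}$ by amounts exponentially small in $N$. This gives condition (b) of Lemma 10. Moreover,
$$\sum_{0<n<N}j_n=\sum_{0<n<N}k\sin2\pi x_n+(x_1-x_0)+(x_{N-1}-x_N).$$
On $\mathcal O$ we have $S_N=\sum_{0\le n<N}k\sin2\pi x_n$. Following the identity along the path gives
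$$\Delta_t=2\ell_t+o(1)\qquad(N\to\infty).\tag{9.7}$$
So (c) holds with $B=3k$.

### Step 4. A stable cutoff

We need a cutoff to regular sites on which one reversal has a small total effect. The idle capacity of a queue provides one.

Let $\delta=1/1000$ and $z_N=0$. Define $z_n$ by Lindley's recursion, and let $i_n$ be its negative part:
$$z_n=d_n-\delta+(z_{n+1})_+,\qquad i_n=(z_n)_-\in[0,\delta].$$
If $i_n>0$, then $d$ has average less than $\delta$ on every interval starting at $n$. Summing the recursion gives $\sum(\delta-i_n)\le\sum d_n$. For two input sequences $d,d'$,
$$|(z_n)_+-(z_n')_+|+|i_n-i_n'|=|z_n-z_n'|\le|d_n-d_n'|+|(z_{n+1})_+-(z_{n+1}')_+|.$$
Summing gives $\sum|i_n-i_n'|\le\sum|d_n-d_n'|$.

Define $\tilde\imath_n$ in the same way with the order of the indices reversed, and put $w_n=\min(i_n,\tilde\imath_n)/\delta\in[0,1]$. Then $w_t>0$ implies $\gamma_t<1/500$. By (9.5),
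$$\sum_n(1-w_n)\le C\sum_nd_n,\qquad\sum_n|w_n-w_n\circ\tau_t|\le CK^{-0.8}\quad\text{on }\mathcal D_t.\tag{9.8}$$

### Step 5. Conclusion

We work on $(\mathcal X,\mu)=(\mathcal O,m)$. Put
$$W_t=\frac{w_t\ell_t}{2k},\qquad\widetilde W_t=1_{\mathcal D_t}\,J_t\,(W_t\circ\tau_t),\qquad s_t=W_t-\widetilde W_t.$$
A change of variables gives condition (a). Each $x_t$ is uniformly distributed, so (9.1), (9.7) and (9.8) yield
$$\alpha\ge k\big(\tfrac12-\kappa-C\vartheta\big).$$

We now bound $I$. Since $|s_t|\le|\sin2\pi x_t|+CK^{-0.8}$, we have $\|s_t\|^2\le\frac12+CK^{-0.8}$. For $r\ne t$, condition (a) gives
$$\int s_ts_r\,dm=\int W_t\,(W_r-W_r\circ\tau_t)\,dm-\int W_t\,(\widetilde W_r-\widetilde W_r\circ\tau_t)\,dm.$$

Wherever either integrand is nonzero, (9.5) shows that $\gamma_t,\gamma_r<1/250$. There $\ell_r\circ\tau_t=\ell_r$ and (9.6) applies. The first integrand is therefore at most $|w_r-w_r\circ\tau_t|$ in modulus. The second is at most
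$$J_r\,\big(|w_r-w_r\circ\tau_t|\circ\tau_r\big)+CK^{-0.4|t-r|}.$$
Change variables by $\tau_r$ in this term, and sum over $r$. By (9.8),
$$\sum_{r\ne t}\Big|\int s_ts_r\,dm\Big|\le2\int_{\mathcal D_t\cap\mathcal O}\sum_r|w_r-w_r\circ\tau_t|\,dm+CK^{-0.4}\le CK^{-0.4}.$$
Thus $I\le\frac12+C\vartheta$.

We may assume $D\le k^2/2$. Apply (7.2) with $R=k\vartheta^{-1/4}$ and let $\kappa\to0$. This gives
$$k\big(\tfrac12-C\sqrt\vartheta\big)\le\sqrt{\big(\tfrac12+C\vartheta\big)\big(D+k^2\sqrt\vartheta\big)}.$$
Hence $D\ge\frac{k^2}2\big(1-C\sqrt\vartheta\big)$. ∎
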